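\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{main}{Theorem}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}

\newcommand{\sub}{\subseteq}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\renewcommand{\O}{\mathcal{O}}
\DeclareMathOperator{\length}{length}

\title{Equations vs.\ Variables for Polynomial Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the solvability of $k$ polynomial equations of bounded degree $d$ in $n$ variables, and the dimension of their solution set, can be determined deterministically in time $2^{k^{O(1)}}$ times a polynomial in the input size. Thus, in bounded degree, Hilbert's Nullstellensatz problem is fixed-parameter tractable in the number of equations. The algorithm comes from an explicit family of $n^dk^{O(1)}$ subspaces, each of dimension $k^{O(1)}$, most of which preserve the codimensions and degrees of all the components of any such system. The factor $n^d$ is optimal, and the construction works in every characteristic. As a corollary, we obtain hitting sets for compositions of bounded-degree polynomials of transcendence degree $k$ in which the exponent of $n$ does not depend on $k$.
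\end{abstract}

\section{Introduction}

Deciding whether polynomials $f_1,\ldots,f_k$ in $n$ variables have a common zero over an algebraically closed field is the most basic task of computational algebraic geometry. It is known as \emph{Hilbert's Nullstellensatz problem}, and it is $\mathsf{NP}$-hard even for quadratic polynomials (see~\cite{Koiran}). When the number $n$ of variables is small, elimination theory solves it efficiently. When instead the number $k$ of equations is small, one expects most of the variables to be redundant. The difficulty is to discard them without using randomness.

\subsection{Equations vs.\ variables}

Throughout, the polynomials have degree at most $d$, which we regard as a constant; the constants in $O(\cdot)$ may depend on $d$. A nonempty variety cut out by $k$ equations has codimension at most $k$, so it meets a random affine subspace of dimension $k$. This reduces the number of variables to $k$, and leads to a \emph{randomized} algorithm whose running time is $2^{O(k)}$ times a polynomial in the input size. Garg and Saxena~\cite{GargSaxena} prove a more general result of this kind, with the transcendence degree of the system in place of $k$.

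In the deterministic algorithms that we know of, the exponent of $n$ grows with $k$:
\begin{itemize}
\item The effective Nullstellensatz of Koll\'ar~\cite{Kollar} reduces the problem to a linear system, whose size is $n$ raised to a power exponential in $k$.
\item For quadratic equations, the real algorithms of Barvinok~\cite{Barvinok} and of Grigoriev and Pasechnik~\cite{GP} run in polynomial time for fixed $k$, the latter in time $n^{O(k)}$.
\item The variety evasive subspace families of Guo~\cite{Guo} replace the random subspace by an explicit list. The list has polynomial size for fixed $k$, again with an exponent that depends on $k$.
\end{itemize}
These results leave the following question open.

\begin{question}
Can a system of $k$ equations of bounded degree be tested for solvability deterministically, in time $g(k)$ times a fixed polynomial in the input size?
\end{question}

We answer it affirmatively, by reducing the number of variables in a way that does not even look at the equations. Let $\KK$ be an algebraically closed field of any characteristic. For $t\in\KK$, let $L_M(t)\sub\KK^n$ be the column span of the matrix
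$$A_M(t)=(t^{ij})_{0\le i<n,\ 1\le j\le M},$$
and for $\bt=(t_1,\ldots,t_d)\in\KK^d$ put
$$\Lambda_M(\bt)=L_M(t_1)+\cdots+L_M(t_d).$$
This is a linear subspace of dimension at most $dM$. The \emph{profile} of a variety $V$ in an affine space $E$ is the multiset of pairs (codimension in $E$, degree), one pair for each irreducible component of $V$. It determines whether $V$ is empty, whether $V$ is irreducible, and the codimension of $V$. Our main result is the following.

\begin{main}[Main result]\label{main:subspaces}
Let $d,k\ge1$ and $M=(k+2)^{(d+2)!}$, and let $S\sub\KK$ be a finite set with $|S|\ge d(k+2)M^2n/\varepsilon$. Let $V\sub\KK^n$ be cut out by $k$ polynomials of degree at most $d$. Then, for all but at most an $\varepsilon$-fraction of $\bt\in S^d$, the profile of $V\cap\Lambda_M(\bt)$ in $\Lambda_M(\bt)$ equals the profile of $V$ in $\KK^n$.
\end{main}

For constant $\varepsilon$ the family has $n^dk^{O(1)}$ members. We note that the factor $n^d$ cannot be improved (see Section~\ref{sec:open}). Taking a majority vote over the family answers the Question.

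\begin{main}\label{main:algorithm}
Fix $d$. There is a deterministic algorithm that, given $k$ polynomials of degree at most $d$ over $\QQ$ or over a finite field, decides whether they have a common zero over the algebraic closure and computes the dimension of their zero set. Its running time is $2^{k^{O(1)}}L^{O(1)}$, where $L$ is the input size.
\end{main}

In particular, the problem is in deterministic polynomial time for up to $(\log n)^c$ equations, where $c=c(d)>0$. The dependence on $k$ is worse than that of the randomized algorithm, and we prove nothing useful for unbounded degree.

\subsection{Independence vs.\ characteristic}

Theorem~\ref{main:subspaces} is deduced from a statement about algebraic independence. A substitution of variables is called \emph{faithful} for a set of polynomials if it preserves their transcendence degree. Explicit faithful substitutions were introduced to identity testing by Beecken, Mittmann and Saxena~\cite{BMS}, following the rank extractors of Dvir, Gabizon and Wigderson~\cite{DGW}, and were developed further by Agrawal, Saha, Saptharishi and Saxena~\cite{ASSS}.

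The most efficient of these constructions use the Jacobian criterion, which fails in small characteristic. Pandey, Saxena and Sinhababu~\cite{PSS} gave a criterion valid in every characteristic, and Chatterjee and Saptharishi~\cite{CS} used it to construct faithful substitutions when the inseparable degree is bounded. These works also treat polynomials of large degree, but the families they produce have an exponent that grows with the transcendence degree.

For bounded degree, Theorem~\ref{theo:image} below gives a family whose size is polynomial in both $n$ and the transcendence degree, with no assumption on the characteristic or the inseparable degree. It has the following consequence. Recall that a \emph{hitting set} for a class of polynomials is a set of points on which no nonzero member of the class vanishes identically.

\begin{proposition}\label{main:hitting}
Fix $d$. Consider the $n$-variate polynomials of degree at most $D$ of the form $C(f_1,\ldots,f_m)$, where $C$ is an arbitrary polynomial and $f_1,\ldots,f_m$ have degree at most $d$ and transcendence degree at most $k$. In every characteristic, this class has an explicit hitting set of size
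$$2^{k^{O(1)}}\,n^d\,(D+1)^k.$$
\end{proposition}

\subsection{Proof overview}

The core of the proof is to show that a polynomial map $F$ of degree $d$, with an image of small dimension, keeps essentially the same image when restricted to $\Lambda_M(\bt)$ (Theorem~\ref{theo:image}). Suppose we had a point $x$ at which the reduced fiber of $F$ is smooth, of the expected dimension. Its tangent space is a linear subspace of small codimension. By a lemma of Gabizon and Raz~\cite{GR}, one parameter $t_d$ then suffices to produce a transversal subspace $U$, and $F(x+U)$ is dense in the image of $F$.

It remains to find $x$. In characteristic zero one would ask for a Jacobian minor to be nonzero at $x$. We ask instead that the intersection multiplicity of the fiber with a subspace through $x$ be as small as possible, and prove that this forces smoothness (Lemma~\ref{lemma:smooth}). Crucially, this is an open condition on a small number of Taylor coefficients of $F$ at $x$ (Lemma~\ref{lemma:open}), and these are polynomials in $x$ of degree at most $d-1$. By induction on the degree, the parameters $t_1,\ldots,t_{d-1}$ therefore supply $x$.

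To pass from images to varieties, we apply this result to the map that sends an affine subspace of dimension $k+1$ to the restriction of the system to that subspace. The conclusion is that a general affine subspace inside $\Lambda_M(\bt)$ sees the same equations as a general affine subspace of $\KK^n$. Bertini's theorem completes the proof.

We note that recursing on derivatives is a feature of~\cite{ASSS}, that the use of higher Taylor coefficients in positive characteristic comes from~\cite{PSS}, and that summing $d$ independent generators for linear tests to handle degree $d$ is reminiscent of~\cite{BV,Viola}.

\paragraph{Paper organization.}
Section~\ref{sec:tangent} collects the algebraic geometry that we use and proves the two lemmas on fibers. Section~\ref{sec:image} treats images of polynomial maps, and Section~\ref{sec:variety} deduces Theorem~\ref{main:subspaces}. Theorem~\ref{main:algorithm} and Proposition~\ref{main:hitting} are proved in Section~\ref{sec:apps}. Section~\ref{sec:open} discusses sharpness and some remaining questions.

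\section{Tangent spaces and fibers}\label{sec:tangent}

\subsection{Background from algebraic geometry}

A \emph{variety} is a Zariski closed subset of an affine space over $\KK$, and $\VV(f_1,\ldots,f_k)$ denotes the common zero set of $f_1,\ldots,f_k$. A property holds for a \emph{general} point of an irreducible variety if it holds on a dense open subset. A map is \emph{dominant} if its image is dense. Polynomials $f_1,\ldots,f_\rho$ are algebraically independent if and only if the map $(f_1,\ldots,f_\rho)\colon\KK^n\to\KK^\rho$ is dominant.

We write $e(\lambda;R)$ for the Hilbert--Samuel multiplicity of a local ring $R$ with respect to a system of parameters $\lambda$. It is a positive integer. We need two standard facts about it.

\begin{fact}[{\cite[Theorems 14.7 and 17.11]{Matsumura}}]\label{fact:assoc}
If $R$ is a Cohen--Macaulay local ring and $\lambda$ is a system of parameters, then
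$$\length R/(\lambda)=\sum_{\p}\length(R_\p)\cdot e(\lambda;R/\p),$$
where $\p$ runs over the minimal primes of $R$.
\end{fact}

\begin{fact}[{\cite[Theorem 40.6]{Nagata}}]\label{fact:one}
Let $x$ be a point of an irreducible variety $C$. If $e(\lambda;\O_{C,x})=1$ for some system of parameters $\lambda$, then $C$ is smooth at $x$.
\end{fact}

\subsection{Notation}

For the rest of this section, $F=(f_1,\ldots,f_\rho)\colon\KK^n\to\KK^\rho$ is a dominant polynomial map, with $\rho\ge1$. For $x\in\KK^n$, let $Z_x$ be the fiber through $x$, that is, the scheme defined by the polynomials $f_i-f_i(x)$.

For a linear subspace $U\sub\KK^n$ of dimension $\rho$, let $\ell(x,U)$ be the length of the local ring of $Z_x\cap(x+U)$ at $x$. Explicitly, if $u_1,\ldots,u_\rho$ is a basis of $U$ and
\begin{equation}\label{eq:taylor}
g_i(y)=f_i(x+y_1u_1+\cdots+y_\rho u_\rho)-f_i(x),
\end{equation}
then $\ell(x,U)$ is the dimension over $\KK$ of $\KK[y]_\m/(g_1,\ldots,g_\rho)$, where $\m=(y_1,\ldots,y_\rho)$. It is finite precisely when $x$ is an isolated point of $Z_x\cap(x+U)$. Put
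$$\mu(F)=\min_{x,U}\ \ell(x,U).$$
Since $F$ is dominant, it has a fiber of pure dimension $n-\rho$. At a smooth point of the underlying variety of such a fiber, a complement $U$ of the tangent space gives a finite length. Hence $\mu(F)$ is finite.

We note that $\mu(F)=1$ exactly when the Jacobian of $F$ has rank $\rho$ somewhere. This can fail in characteristic $p$. For example, the dominant map $(x_1,\,x_2,\,x_1x_3^p+x_2x_4^p)$ has Jacobian rank $2$ at every point, and its general fiber is a line counted $p$ times.

\subsection{Smoothness of fibers of minimal multiplicity}

The next lemma is our substitute for the Jacobian criterion.

\begin{lemma}[Minimal multiplicity forces smoothness]\label{lemma:smooth}
If $\ell(x,U)=\mu(F)$ for some $U$, then the variety underlying $Z_x$ is smooth at $x$, of dimension $n-\rho$.
\end{lemma}
\begin{proof}
Write $\mu=\mu(F)$, $Z=Z_x$ and $R=\O_{Z,x}$. Let $\lambda=(\lambda_1,\ldots,\lambda_{n-\rho})$ be affine forms cutting out $x+U$. Since $R/(\lambda)$ has finite length, $\dim R\le n-\rho$. Since $Z$ is defined by $\rho$ equations, $R$ is therefore a complete intersection of dimension $n-\rho$. In particular it is Cohen--Macaulay, and $\lambda$ is a system of parameters.

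Every irreducible component $C$ of $Z$ through $x$ has dimension $n-\rho$. Let $m_C$ be the length of the local ring of $Z$ at the generic point of $C$. By Fact~\ref{fact:assoc},
\begin{equation}\label{eq:sum}
\mu=\sum_{C\ni x}m_C\cdot e(\lambda;\O_{C,x}).
\end{equation}

We claim that $m_C\ge\mu$ for each such $C$. Choose a smooth point $z$ of $C$ that lies on no other component of $Z$. Let $U'$ be a complement of the tangent space $\T_zC$, and let $\lambda'$ be $n-\rho$ affine forms cutting out $z+U'$. Then $\lambda'$ generates the maximal ideal of the regular local ring $\O_{C,z}$, so $e(\lambda';\O_{C,z})=1$. The ring $\O_{Z,z}$ is again a complete intersection, and its only minimal prime corresponds to $C$. Moreover $Z_z=Z$, because $F(z)=F(x)$. Fact~\ref{fact:assoc} thus gives $\ell(z,U')=m_C$, and the claim follows from the definition of $\mu$.

By the claim, the sum in~\eqref{eq:sum} has a single term, and in that term $e(\lambda;\O_{C,x})=1$. So only one component passes through $x$, and it is smooth there by Fact~\ref{fact:one}.
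\end{proof}

It is essential that the minimum defining $\mu(F)$ is taken over $U$ as well as $x$. In characteristic $2$, the map $x_1^3+x_2^2$ has $\ell(x,U)=2$ at every point when $U$ is the $x_2$-axis, yet its fiber through the origin is a cusp.

We next check that small multiplicity is an open condition.

\begin{lemma}\label{lemma:open}
Let $\mathcal{G}$ be the vector space of tuples $g=(g_1,\ldots,g_\rho)$ of polynomials in $y_1,\ldots,y_\rho$ of degree at most $d$ with zero constant term. For every integer $\mu\ge1$, the set
$$\Omega_\mu=\{g\in\mathcal{G}\mid\dim_\KK\KK[y]_\m/(g)\le\mu\}$$
is Zariski open.
\end{lemma}
\begin{proof}
Put $h(j)=\dim_\KK\KK[y]/((g)+\m^j)$. This is a nondecreasing function with $h(0)=0$. We show that $g\in\Omega_\mu$ if and only if $h(\mu+1)\le\mu$.

The forward direction is clear. Conversely, if $h(\mu+1)\le\mu$, then $h(j)=h(j+1)$ for some $j\le\mu$, that is, $\m^j\sub(g)+\m^{j+1}$. By Nakayama's lemma, $\m^j\sub(g)$ in $\KK[y]_\m$. Hence $\dim_\KK\KK[y]_\m/(g)=h(j)\le\mu$.

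Finally, $h(\mu+1)\le\mu$ is a lower bound on the rank of the linear map $(a_1,\ldots,a_\rho)\mapsto\sum_ia_ig_i$ over $\KK[y]/\m^{\mu+1}$. This is an open condition on $g$.
\end{proof}

\section{Images vs.\ subspaces}\label{sec:image}

This section contains the main step of the argument.

\begin{theorem}\label{theo:image}
Let $F\colon\KK^n\to\KK^m$ be a polynomial map of degree at most $d$, and suppose that the closure $Y$ of its image has dimension at most $\rho$. Let $M\ge(\rho+1)^{(d+1)!/2}$ be an integer, and let $S\sub\KK$ be a nonempty finite set. Then, for $\bt$ uniform in $S^d$,
$$\Pr\big[F(\Lambda_M(\bt))\text{ is dense in }Y\big]\ge1-\frac{dnM^2}{|S|}.$$
\end{theorem}

Equivalently, with this probability the coordinates of $F$ satisfy no more algebraic relations on $\Lambda_M(\bt)$ than they do on $\KK^n$.

\subsection{Transversals to a linear subspace}

We use the following lemma of Gabizon and Raz, whose short proof we recall.

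\begin{fact}[\cite{GR}]\label{fact:GR}
Let $T\sub\KK^n$ be a linear subspace of codimension $\rho\ge1$. For all but at most $n\rho^2$ values of $t\in\KK$, the subspace $L_\rho(t)$ has dimension $\rho$ and meets $T$ only in $0$.
\end{fact}
\begin{proof}
Let $B$ be a $\rho\times n$ matrix with kernel $T$. View its rows as the coefficient vectors of univariate polynomials $b_1,\ldots,b_\rho$. After row operations, their degrees satisfy $0\le e_1<\cdots<e_\rho<n$.

The $(a,j)$ entry of $BA_\rho(t)$ is $b_a(t^j)$. The term of a permutation $\sigma$ in the determinant therefore has degree $\sum_a\sigma(a)e_a$ in $t$. By the rearrangement inequality, this is maximized only by the identity. Thus $\det BA_\rho(t)$ is a nonzero polynomial of degree at most $n\rho^2$, and every $t$ that is not a root has the required property.
\end{proof}

\subsection{Induction on the degree}

\begin{proof}[Proof of Theorem~\ref{theo:image}]
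We induct on $d$. If $d=0$, then $F$ is constant, $\Lambda_M(\bt)$ is the zero subspace, and there is nothing to prove.

Let $d\ge1$. We may assume that $\dim Y=\rho\ge1$. Choose $\rho$ algebraically independent coordinates of $F$, which define a dominant map $F_0\colon\KK^n\to\KK^\rho$. It suffices to show that $F_0(\Lambda_M(\bt))$ is dense in $\KK^\rho$ with the stated probability. Indeed, in that case the closure of $F(\Lambda_M(\bt))$ has dimension at least $\rho$, and so equals the irreducible variety $Y$.

Put $\mu=\mu(F_0)$, and fix $x_0$ and $U_0$ with $\ell(x_0,U_0)=\mu$, together with a basis of $U_0$. Formula~\eqref{eq:taylor}, for this basis, defines a polynomial map
$$G\colon\KK^n\to\mathcal{G},\qquad x\mapsto(g_1,\ldots,g_\rho).$$
It has three properties.
\begin{enumerate}
\item\label{item:deg} $G$ has degree at most $d-1$, because the coefficient of a monomial of degree $j\ge1$ in $g_i$ has degree at most $d-j$ in $x$.
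\item\label{item:dim} The dimension $\rho'$ of the closure of its image satisfies
$$\rho'+1\le\rho\binom{\rho+d}{d}+1\le(\rho+1)^{d+1}.$$
Consequently $(\rho'+1)^{d!/2}\le M$.
\item\label{item:open} $G(x)\in\Omega_\mu$ if and only if $\ell(x,U_0)=\mu$. In particular, $G(x_0)\in\Omega_\mu$.
\end{enumerate}

Let $\Lambda'=\Lambda_M(t_1,\ldots,t_{d-1})$. By Items~(\ref{item:deg}) and~(\ref{item:dim}), the induction hypothesis applies to $G$. So, except with probability at most $(d-1)nM^2/|S|$, the set $G(\Lambda')$ is dense in the closure of $G(\KK^n)$. Fix $t_1,\ldots,t_{d-1}$ for which this holds.

The set $\Omega_\mu$ is open by Lemma~\ref{lemma:open}, and it meets $G(\KK^n)$ by Item~(\ref{item:open}). Therefore it meets $G(\Lambda')$. That is, there is $x\in\Lambda'$ with $\ell(x,U_0)=\mu$. By Lemma~\ref{lemma:smooth}, the variety $Z=F_0^{-1}(F_0(x))$ is smooth at $x$, and its tangent space $T=\T_xZ$ has codimension $\rho$.

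Note that $x$ and $T$ were chosen without reference to $t_d$. Since $\rho\le M$, Fact~\ref{fact:GR} shows that, except with probability at most $nM^2/|S|$ over $t_d$, the subspace $U=L_\rho(t_d)$ is a complement of $T$. In that case the tangent space of $Z\cap(x+U)$ at $x$ is contained in $T\cap U=0$. So $x$ is an isolated point of a fiber of the restriction of $F_0$ to $x+U$. By the theorem on the dimension of fibers, the image of this restriction has dimension $\dim U=\rho$, and so is dense in $\KK^\rho$.

Finally, $x+U\sub\Lambda'+L_M(t_d)=\Lambda_M(\bt)$. Adding the two failure probabilities completes the inductive step.
\end{proof}

\section{Varieties vs.\ subspaces}\label{sec:variety}

\subsection{General restrictions of a system}

Fix a system $f=(f_1,\ldots,f_k)$ of polynomials of degree at most $d$ on $\KK^n$, and an integer $s\ge1$. Let $W$ be the vector space of $k$-tuples of polynomials of degree at most $d$ in $y_1,\ldots,y_s$. Define the \emph{restriction map}
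$$R\colon(\KK^n)^{s+1}\to W,\qquad(v_0,\ldots,v_s)\mapsto f(v_0+y_1v_1+\cdots+y_sv_s).$$
We call a linear subspace $\Lambda\sub\KK^n$ \emph{$s$-representative} for $f$ if $R(\Lambda^{s+1})$ is dense in the closure of the image of $R$.

\begin{proposition}\label{prop:rep}
Let $M\ge(k(s+1)^d+1)^{(d+1)!/2}$. For $\bt$ uniform in $S^d$, the subspace $\Lambda_M(\bt)$ is $s$-representative for $f$ with probability at least $1-d(s+1)nM^2/|S|$.
\end{proposition}
\begin{proof}
The map $R$ has degree at most $d$ in its $(s+1)n$ variables, and $\dim W=k\binom{s+d}{d}\le k(s+1)^d$. Let $\widetilde\Lambda_M(\bt)$ be the subspace of $\KK^{(s+1)n}$ defined in the same way as $\Lambda_M(\bt)$, with $(s+1)n$ in place of $n$. By Theorem~\ref{theo:image}, with the stated probability $R(\widetilde\Lambda_M(\bt))$ is dense in the closure of the image of $R$.

If $a$ is the $j$th column of $A_M(t)$, then the $j$th column of the corresponding matrix with $(s+1)n$ rows is
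$$(a,\ t^{nj}a,\ \ldots,\ t^{snj}a).$$
Hence $\widetilde\Lambda_M(\bt)\sub\Lambda_M(\bt)^{s+1}$, and the result follows.
\end{proof}

We need two standard properties of the profile. The first is a form of Bertini's theorem.

\begin{lemma}\label{lemma:bertini}
Let $E$ be a vector space and let $X\sub E$ be cut out by $k$ polynomials. For a general affine map $\varphi\colon\KK^{k+1}\to E$, the variety $\varphi^{-1}(X)$ has the same profile as $X$.
\end{lemma}
\begin{proof}
If $\dim E\le k+1$, then $\varphi$ is surjective. So $\varphi^{-1}(X)$ is, in suitable coordinates, the product of $X$ with an affine space, and it has the same profile.

Otherwise, $\varphi$ identifies $\KK^{k+1}$ with the intersection of $\dim E-k-1$ general affine hyperplanes. Every component $C$ of $X$ has codimension at most $k$. Thus, as we cut by these hyperplanes one at a time, we are always cutting an irreducible variety of dimension at least $2$. By Bertini's theorem~\cite[Th\'eor\`eme 6.3]{Jouanolou}, which holds in every characteristic, the section is irreducible, and it has the same codimension and degree.

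If $C'$ is another component, then $\dim(C\cap C')<\dim C$. The section of $C\cap C'$ is therefore smaller than that of $C$, so the section of $C$ is not contained in that of $C'$. It follows that the sections of the components of $X$ are exactly the components of $\varphi^{-1}(X)$.
\end{proof}

\begin{fact}\label{fact:generic}
Let $Y\sub W$ be an irreducible variety. The profile of $\VV(g)\sub\KK^s$ is the same for all $g$ in some dense open subset of $Y$.
\end{fact}

Fact~\ref{fact:generic} is proved by spreading out the components of the geometric generic fiber. Over a dense open set they remain irreducible and distinct~\cite[\S9.7]{EGA}, and by generic flatness their projective closures keep their dimensions and degrees.

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem~\ref{main:subspaces}]
Let $V=\VV(f)$ and take $s=k+1$. We have
$$(k(k+2)^d+1)^{(d+1)!/2}\le(k+2)^{(d+1)(d+1)!/2}\le M.$$
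By Proposition~\ref{prop:rep}, the subspace $\Lambda=\Lambda_M(\bt)$ is $(k+1)$-representative for all but at most an $\varepsilon$-fraction of $\bt\in S^d$. Fix such a $\bt$.

Let $Y$ be the closure of the image of $R$. By Fact~\ref{fact:generic}, there is a dense open set $Y_0\sub Y$ on which the profile takes a constant value $\pi$. The open set $R^{-1}(Y_0)$ is nonempty, and it meets $\Lambda^{s+1}$ because $\Lambda$ is representative. Hence it is dense in $(\KK^n)^{s+1}$, and its intersection with $\Lambda^{s+1}$ is dense in $\Lambda^{s+1}$.

In other words, $\varphi^{-1}(V)$ has profile $\pi$ both for a general affine map $\varphi\colon\KK^{k+1}\to\KK^n$ and for a general affine map $\varphi\colon\KK^{k+1}\to\Lambda$. By Lemma~\ref{lemma:bertini}, applied with $E=\KK^n$ and with $E=\Lambda$, both $V$ and $V\cap\Lambda$ have profile $\pi$.
\end{proof}

The same argument applies to finer invariants, at the cost of a larger $s$. By the theorem of Ananyan and Hochster~\cite{AH}, there is a number $\sigma(k,d)$ bounding the projective dimension of the quotient of any polynomial ring by $k$ forms of degree at most $d$.

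\begin{proposition}\label{prop:betti}
Suppose that $f_1,\ldots,f_k$ are homogeneous and that $\Lambda$ is $\sigma(k,d)$-representative for them. Then their restrictions to $\Lambda$ generate an ideal with the same graded Betti numbers as $(f_1,\ldots,f_k)$.
\end{proposition}
\begin{proof}
Put $s=\sigma(k,d)$, and let $E$ be $\KK^n$ or $\Lambda$. Pulling back by a general linear map $\KK^s\to E$ preserves the graded Betti numbers. If $\dim E\le s$, it only adds variables. Otherwise the quotient ring has depth at least $\dim E-s$, so we are dividing by a regular sequence of linear forms.

The pulled-back forms are the homogeneous parts of degree $\deg f_i$ of the entries of $R(v_0,\ldots,v_s)$. By generic flatness, their graded Betti numbers are constant on a dense open subset of $Y$. We conclude as in the proof of Theorem~\ref{main:subspaces}.
\end{proof}

\section{Some complexity results for polynomial systems}\label{sec:apps}

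\subsection{Solvability and dimension}

After the reduction, any standard elimination method will do. For completeness we describe one that uses only linear algebra. It rests on Koll\'ar's effective Nullstellensatz~\cite{Kollar}: if $k$ polynomials $g_i$ of degree at most $\delta$, where $\delta\ge3$, have no common zero over the algebraic closure, then $1=\sum_ia_ig_i$ with $\deg(a_ig_i)\le\delta^k$.

\begin{lemma}\label{lemma:small}
Let $\FF$ be $\QQ$ or a finite field. Given $k$ polynomials over $\FF$ of degree at most $d$ in $N$ variables, with input size $L$, one can decide whether their zero set $X$ is empty, and compute its dimension, deterministically in time $2^{O(kN^2)}L^{O(1)}$.
\end{lemma}
\begin{proof}
The dimension of $X$ is the largest size of a set $J$ of coordinates such that $X$ projects dominantly to $\overline\FF^J$. No such set exists if $X$ is empty. The projection is dominant if and only if the system, viewed over the field $\FF(y_J)$, has a zero over the algebraic closure of that field.

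By Koll\'ar's theorem with $\delta=\max(d,3)$, this is decided by a linear system of size $2^{O(kN)}$ whose entries are polynomials of degree at most $d$ in $y_J$. The minors of this system have degree $2^{O(kN)}$. Its rank, and that of the augmented system, can thus be found by evaluating on a grid of $2^{O(kN^2)}$ points, passing to a field extension if $\FF$ is too small. We do this for each of the $2^N$ sets $J$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:algorithm}]
Apply Theorem~\ref{main:subspaces} with $\varepsilon=1/3$ and $|S|=3d(k+2)M^2n$. Over $\QQ$, take $S=\{1,\ldots,|S|\}$. Over a finite field with fewer than $|S|$ elements, take $S$ inside an extension of size at most $|S|^2$, which can be found by exhaustive search.

For each $\bt\in S^d$, substitute
$$x=\big(A_M(t_1)\mid\cdots\mid A_M(t_d)\big)\,y,$$
where $y$ consists of $N=dM=k^{O(1)}$ variables. All of these substitutions together take polynomial time; over $\QQ$, each entry $t^{ij}$ has $O(nM\log|S|)$ bits. The linear map $y\mapsto x$ is onto $\Lambda_M(\bt)$. So the new zero set has the same codimension in $\KK^N$ as $V\cap\Lambda_M(\bt)$ has in $\Lambda_M(\bt)$, and one is empty exactly when the other is.

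Compute these codimensions by Lemma~\ref{lemma:small}, counting the empty set as having infinite codimension. At least two thirds of them equal the codimension of $V$, so the majority value is the answer.
\end{proof}

\subsection{Hitting sets}

We will use Perron's theorem~\cite{Ploski}. It says that over any field, $N+1$ nonconstant polynomials in $N$ variables, of degrees $d_0,\ldots,d_N$, satisfy a nonzero polynomial relation of weighted degree at most $d_0\cdots d_N$, where the $i$th argument has weight $d_i$.

\begin{proof}[Proof of Proposition~\ref{main:hitting}]
Put $M=(k+1)^{(d+1)!/2}$ and $N=dM$. Fix sets $S,S',S''\sub\KK$ of sizes $dnM^2+1$, $kd^k+1$ and $D+1$, respectively. The hitting set consists of the points
$$\big(A_M(t_1)\mid\cdots\mid A_M(t_d)\big)\,y,$$
where $\bt\in S^d$ and where, for some $J\sub[N]$ with $|J|\le k$, the coordinates of $y$ in $J$ lie in $S''$ and the others lie in $S'$. Its size is at most $|S|^d\,2^N|S'|^N(D+1)^k$, as claimed.

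Let $F=(f_1,\ldots,f_m)$. Let $Y$ be the closure of its image, and $\rho=\dim Y\le k$. Suppose that $C(F)\ne0$, so that $C$ does not vanish identically on $Y$. By Theorem~\ref{theo:image}, for some $\bt\in S^d$ the substituted map $g(y)$ has image dense in $Y$.

Say that $g_1,\ldots,g_\rho$ are algebraically independent. Choose $J$ with $|J|=\rho$ such that these polynomials, together with the variables $y_i$ for $i\notin J$, form a transcendence basis of $\KK(y)$. For $j\in J$, Perron's theorem gives a relation between $y_j$ and this basis, of weighted degree at most $d^\rho$. The relation must involve $y_j$. Its leading coefficient with respect to $y_j$, evaluated at the basis, is a nonzero polynomial $c_j(y)$ of degree at most $d^\rho$.

The product $\prod_{j\in J}c_j$ has degree less than $|S'|$. We can therefore fix the coordinates outside $J$ to values in $S'$ so that the product stays nonzero. On the resulting $\rho$-dimensional slice, every $y_j$ with $j\in J$ is algebraic over $\KK(g_1,\ldots,g_\rho)$. Hence $g_1,\ldots,g_\rho$ remain algebraically independent, and the image of the slice is dense in $Y$.

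Thus $C(g)$ restricts to a nonzero polynomial of degree at most $D$ on the slice. It is nonzero at some point of $(S'')^J$.
\end{proof}

\section{Discussion and open questions}\label{sec:open}

The size of the family in Theorem~\ref{main:subspaces} is optimal as a function of $n$, already for $k=1$. A form of degree $d$ vanishes on a subspace of dimension at most $N$ as soon as its coefficients satisfy at most $\binom{N+d-1}{d}$ linear conditions. So, given fewer than $\binom{n+d-1}{d}/\binom{N+d-1}{d}$ such subspaces, some nonzero form vanishes on all of them. None of them then preserves the codimension of its zero set.

Theorem~\ref{main:algorithm} has no analogue for real solutions unless $\mathsf{FPT}=\mathsf{W[1]}$. The following reduction is simple and may well be known. Given integers $a_1,\ldots,a_n$, consider the three quadratic equations
$$\sum_jx_j^2=1,\qquad\sum_ja_jx_j^2=u,\qquad\sum_ja_j^2x_j^2=u^2.$$
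They imply $\sum_j(a_j-u)^2x_j^2=0$, so they have a real solution $x$ precisely when $u\in\{a_1,\ldots,a_n\}$. Take $k$ copies, one for each of $k$ lists of integers, and add the equation $u_1+\cdots+u_k=0$. This encodes the $\mathsf{W[1]}$-hard problem $k$-SUM~\cite{DF,ALW} by $3k+1$ equations. Thus the growing exponent in the algorithms of~\cite{Barvinok,GP} appears to be unavoidable over $\RR$, although it can be avoided over algebraically closed fields.

Several questions remain. The dimension of our subspaces is a power of $k$ whose exponent is factorial in $d$, because every step of the induction raises the number of polynomials to a power. Is there an explicit family of polynomial size whose members have dimension $O(k)$? Relatedly, can the factor $2^{k^{O(1)}}$ in Theorem~\ref{main:algorithm} be lowered to $2^{O(k)}$, matching the randomized algorithm?

Finally, Lemma~\ref{lemma:smooth} makes no assumption on the degree. It would be interesting to use it to construct faithful substitutions for sparse polynomials of large degree in small characteristic, without the bound on the inseparable degree that is needed in~\cite{CS}.

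\end{document}
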